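# Kostka Polynomials of Classical Types and Energy Functions

Claude

*Autonomous unpublished manuscript*

**Abstract**

The Kostka polynomials of types $B_n$, $C_n$ and $D_n$ are written, for every pair of dominant weights, as sums of the energy over paths of twisted affine type $A$. Two families of parabolic Kostka polynomials are treated at the same time, by extending the $X=K$ theorem from large rank to finite rank. As an application, level one branching functions of $A^{(2)}_{2m-1}/so_{2m}$ are obtained as limits of Kostka polynomials of type $B$.

## 1. Introduction

A one dimensional sum of a solvable lattice model counts paths in a tensor product of finite crystals, weighted by the energy function [KMN]. Nakayashiki and Yamada [NY] proved that in type $A$ the energy is the charge of Lascoux and Schützenberger [LS]. Thus the Kostka polynomials are one dimensional sums. Their result was extended to rectangular crystals and parabolic Kostka polynomials in [SW, S1, S2].

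Lusztig [Lu] defined Kostka polynomials $K_{\lambda\mu}(q)$ for every root system. Their coefficients are nonnegative, and a long-standing problem asks for a formula which displays this. For the classical types the following is known.

- The case $\mu=0$ is treated in [LL, JK].
- Lecouvey, Okado and Shimozono [LOS] identified one dimensional sums of *large rank* with stable parabolic Kostka polynomials. This is the $X=K$ theorem.
- Choi, Kim and Lee [CKL] gave energy formulas for type $C_n$, and for type $B_n$ with spin weights.
- Gerber, Ion, Lecouvey and Lenart [GILL] treated column crystals of finite rank. They cover type $C_n$, and type $D_n$ for pairs of partitions or half-integer partitions. In type $B_n$ they need unequal parameters, namely $(-q,q^2)$ for integer weights.

As far as we know, this leaves open type $B_n$ with integer weights, type $D_n$ with integer weights and $\lambda_n\mu_n<0$, and the parabolic polynomials outside the stable range.

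Our main theorem (Theorem 4.1) gives an energy formula for all Kostka polynomials of classical type. It also covers the parabolic polynomials of $sp_{2n}$ with Levi subalgebra $\bigoplus gl_{s_j}$, and those of $so_M$ with Levi subalgebra $\bigoplus gl_{s_j}\oplus so_\ell$ when all $s_j\le\ell$ (and most cases with $s_j=\ell+1$). It rests on a finite rank $X=K$ theorem for rectangular crystals (Theorem 4.2). Exceptional root systems and the other parabolic subalgebras are not covered.

Here is the special case which settles type $B_n$. The notation is explained in §2 and §3.

**Theorem 1.1.** *Let $\lambda,\mu$ be partitions with at most $n$ parts, and let $m>\max(\lambda_1,\mu_1,3)$. Consider the crystal $B=B^{m-\mu_1,1}\otimes\cdots\otimes B^{m-\mu_n,1}$ of type $A^{(2)}_{2m-1}$. Of the two vectors*
$$(\lambda'_1-n,\ \lambda'_2-n,\dots,\lambda'_m-n),\qquad (n+1-\lambda'_1,\ \lambda'_2-n,\dots,\lambda'_m-n),$$
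*let $\gamma$ be the one with $|\gamma|\equiv|B|\pmod 2$. Then*
$$K^{B_n}_{\lambda\mu}(q)=q^{(|\gamma|+|B|)/2}\sum_b q^{D(b)},$$
*where $b\in B$ runs over the elements of weight $\gamma$ with $\varepsilon_0(b)\le1$ and $\varepsilon_1(b)=\dots=\varepsilon_{m-1}(b)=0$.*

The highest weight condition is imposed away from the node $m$, while the energy $D$ is the usual one attached to the node $0$.

In §2 we recall the crystals and the Kostka polynomials, and in §3 the energy function and the results we quote. §4 contains the theorems and their applications, and §5 the proofs. Some classical character identities are collected in the Appendix.

## 2. Review of Crystals and Kostka Polynomials

### 2.1. Kirillov–Reshetikhin crystals

We use Kac's numbering of the nodes and Kashiwara's tensor product rule. We assume $m\ge4$ and consider the crystals $B^{r,s}$, $s\ge1$, of the following types [FOS].

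| type | classical group $G$ | heights | kind |
|---|---|---|---|
| $A^{(2)}_{2m-1}$ | $Sp_{2m}$ | $r\le m$ | I |
| $A^{(2)}_{2m}$ | $Sp_{2m}$ | $r\le m$ | II |
| $B^{(1)}_{m}$ | $SO_{2m+1}$ | $r\le m-1$ | I |
| $D^{(1)}_{m}$ | $SO_{2m}$ | $r\le m-2$ | I |
| $D^{(2)}_{m+1}$ | $SO_{2m+1}$ | $r\le m-1$ | II |

Each $B^{r,s}$ is perfect of level $s$. Its classical components $B(\nu)$ are obtained from the rectangle $(s^r)$ by removing vertical dominoes (kind I) or boxes (kind II). For $B=\bigotimes_jB^{r_j,s_j}$ put $|B|=\sum r_js_j$.

A level zero weight $\gamma\in\mathbf Z^m$ is written $y^\gamma$, and $|\gamma|=\sum\gamma_a$. Put $t=q^{1/2}$ and $v_a=t/y_a$. We record the null root by powers of $q$, in such a way that
$$e^{\alpha_a}=y_a/y_{a+1}=v_{a+1}/v_a\quad(1\le a<m),\qquad e^{\alpha_0}=\begin{cases}v_1v_2&\text{(I)}\\ v_1&\text{(II).}\end{cases}$$
So the nodes $0,\dots,r-1$ give a root system $D_r$ (I) or $B_r$ (II) in the variables $v_1,\dots,v_r$. For this root system $e^{\Lambda_0}$ is the spin weight $(v_1\cdots v_r)^{1/2}$. We regard $D_1$ as empty.

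In type $A^{(2)}_{2m-1}$ the exchange of the nodes $0$ and $1$ induces a unique involution $\sigma$ of $B$ (see [N, §5]). It acts factorwise and changes the sign of $\gamma_1$.

### 2.2. Kostka polynomials

Let $\mathfrak g=sp_M$ or $so_M$. Fix a standard Levi subalgebra and a dominant character of it:
$$gl_{s_1}\oplus\cdots\oplus gl_{s_p}\oplus\mathfrak g_\ell,\qquad \mu=(a_1^{s_1},\dots,a_p^{s_p},0,\dots,0),\quad a_1\ge\dots\ge a_p\ge0 .$$
Here $\mathfrak g_\ell=sp_\ell$ or $so_\ell$, $n=\sum s_j$ and $M=2n+\ell$. For $so_M$ with $\ell\le1$ the $a_j$ may all be half-integers.

Let $R(\mathfrak n)$ be the set of positive roots outside the Levi subalgebra. Define $\sum_\beta\mathcal P_q(\beta)x^\beta=\prod_{\alpha\in R(\mathfrak n)}(1-qx^\alpha)^{-1}$ and, for dominant $\lambda$,
$$K_{\lambda\mu}(q)=\sum_{w\in W}\operatorname{sgn}(w)\,\mathcal P_q\big(w(\lambda+\rho)-\mu-\rho\big).\tag{2.1}$$
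Let $\chi_\lambda$ be the Weyl character and let $[x^\mu]$ denote a coefficient. Two equivalent forms of (2.1) are
$$K_{\lambda\mu}=[x^\mu]\ \chi_\lambda(x)\frac{\prod_{\alpha>0}(1-x^{-\alpha})}{\prod_{\alpha\in R(\mathfrak n)}(1-qx^{-\alpha})},\tag{2.2}$$
$$\mathcal O_\mu:=\sum_\lambda K_{\lambda\mu}\chi_\lambda=\sum_{w\in W}w\left(\frac{x^\mu}{\prod_{\alpha>0}(1-x^{-\alpha})\prod_{\alpha\in R(\mathfrak n)}(1-qx^\alpha)}\right).\tag{2.3}$$
In type $D$, $\bar\lambda$ denotes $\lambda$ with the sign of the last coordinate changed. In type $B$ we put $\bar\lambda=\lambda$.

The ordinary Kostka polynomials have all $s_j=1$. We take $\ell=0$ in type $C$ and $\ell=1$ in type $B$. In type $D$ we take $\ell=2$ if $\mu=\bar\mu$. Otherwise we take $\ell=0$, and use $K_{\lambda\mu}=K_{\bar\lambda\bar\mu}$ to make $a_p>0$.

## 3. Energy Functions

### 3.1. Definition

For two of the above crystals there is a unique isomorphism $\iota:b_1\otimes b_2\mapsto b_2'\otimes b_1'$. Put $d_0=1$ for kind I and $d_0=\frac12$ for kind II.

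The energy function $H(b_1,b_2)$ vanishes on the product of the elements of highest weight. Under $\tilde e_0$ it changes by $-d_0$ if $\tilde e_0$ acts on the left factor of both $b_1\otimes b_2$ and $b_2'\otimes b_1'$. It changes by $+d_0$ if $\tilde e_0$ acts on the right factor of both. It is constant along all other arrows. The sign is opposite to that of [NY].

On the component $B(\nu)\subset B^{r,s}$ put $D=(rs-|\nu|)/2$. For $b=b_1\otimes\cdots\otimes b_p\in B$, let $b_j^{(i)}$ be the result of moving $b_j$ to the $i$-th place by $\iota$. Define
$$\operatorname{ind}(j)=D(b_j^{(1)})+\sum_{i<j}H(b_i,b_j^{(i+1)}),\qquad D(b)=\sum_j\operatorname{ind}(j),\qquad \operatorname{ch}B=\sum_{b\in B}q^{D(b)}y^{\operatorname{wt}b}.$$
The function $D$ is constant on classical components, and is unchanged when the factors are permuted by $\iota$.

### 3.2. Results used in the proof

Let $\mathcal D_w$ be the Demazure operator of an element $w$ of the extended affine Weyl group. Let $T_\beta$ be the translation by $\beta$, and $\omega_r=(1^r)$. The next theorem is a form of the main theorem of [N] and its corollary.

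**Theorem 3.3** ([N]). *Let $B=B^{r,s}\otimes B'$, where $B'=\bigotimes_jB^{r_j,s_j}$ and all $s_j\le s$.*

1. *If $\varepsilon_0(b)>s$, then $D(\tilde e_0b)=D(b)+d_0$.*
2. *We have $e^{s\Lambda_0}\operatorname{ch}B=q^{C}\,\mathcal D_{T_{-\omega_r}}\big(e^{s\Lambda_0}\operatorname{ch}B'\big)$, where $C=rs/2+\sum_js_j\min(r,r_j)$.*

Now order the factors of $B$ by decreasing height. Divide variables $w_1,\dots,w_n$, $n=\sum s_j$, into consecutive blocks of sizes $s_1,s_2,\dots$. Write $i\prec j$ if $i$ lies in an earlier block than $j$. Put $\mathbf r=(r_1^{s_1},r_2^{s_2},\dots)$ and
$$\Omega(w)=\frac{\prod_{i<j}(1-w_j/w_i)}{\prod_{i\prec j}(1-qw_j/w_i)}.$$
Such fractions are always expanded in powers of $t$.

**Theorem 3.4** ([LOS], with [SW, S1, S2] for type $A$). *For large $m$, the coefficient of $\chi_\lambda$ in $\operatorname{ch}B$ is*
$$\sum_{\nu,\kappa}t^{|\kappa|}c^\nu_{\kappa\lambda}\,[w^{\mathbf r}]\,\Omega(w)s_{\nu'}(w).$$
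*Here $c^\nu_{\kappa\lambda}$ is the Littlewood–Richardson coefficient, and $\kappa$ runs over the partitions with even columns (I) or over all partitions (II).*

Let $E(w)=\sum E_kw^k$ be the series of elementary symmetric functions of an alphabet $Y$. Define a symmetric function, independent of $m$, by
$$F_B=[w^{\mathbf r}]\ \Omega(w)\Phi_G(w)\Phi(w)\prod_iE(w_i).\tag{3.1}$$
Here $\Phi_G=\prod_{i\le j}(1-w_iw_j)$ for symplectic $G$, and $\Phi_G=\prod_{i<j}(1-w_iw_j)$ for orthogonal $G$. Further
$$\Phi^{-1}=\prod_{i\le j}(1-qw_iw_j)\quad\text{(I)},\qquad \Phi^{-1}=\prod_i(1-tw_i)\prod_{i<j}(1-qw_iw_j)\quad\text{(II)}.$$
Thus $\Phi=\sum_\kappa t^{|\kappa|}s_{\kappa'}(w)$. Let $\pi_m$ be evaluation of symmetric functions at the eigenvalues of the torus of $G$. By (A.1), Theorem 3.4 says that $\operatorname{ch}B=\pi_mF_B$ for large $m$.

The last result is needed only for Theorem 4.1 (2). It concerns the column crystals of type $C_k^{(1)}$. For these $d_0=1$, and $D=0$ on a single column.

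**Theorem 3.5** ([GILL]). *Let $\lambda,\mu\subset(k^n)$. Sum $q^{D}$ over the classical highest weight elements of weight $(n-\lambda'_k,\dots,n-\lambda'_1)$ in $\bigotimes_iB^{k-\mu_i,1}$ of type $C^{(1)}_k$. The result is the sum (2.1) of type $C_n$ with the long roots omitted from $\mathcal P_q$.*

## 4. Kostka Polynomials in Terms of the Energy Function

We keep the notation of §2.2 and assume one of the following.

- **(C)** $\mathfrak g=sp_M$ and $\ell=0$.
- **(O)** $\mathfrak g=so_M$, $s_j\le\ell+1$ for all $j$, and $s_j\le\ell$ whenever $a_j=0$.

Every ordinary Kostka polynomial of type $B$, $C$ or $D$ satisfies (C) or (O).

Put $\theta=0$ if $\lambda,\mu$ have integer coordinates, and $\theta=1$ if they have half-integer coordinates. Let $\lambda^+,\mu^+$ be the partitions formed by the integer parts of the absolute values of the coordinates. Let $\lambda'$ be the conjugate of $\lambda^+$. Choose $m\ge4$ with $m\ge\lambda_1^+$ and $m>\mu_1^+$, and set
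$$B=\bigotimes_jB^{r_j,s_j}\ \text{ of type }A^{(2)}_{2m-1+\theta},\qquad r_j=m-\lfloor a_j\rfloor .$$

In case (C), let $\mathcal T(\lambda,\mu)$ be the set of classical highest weight elements of $B$ of weight $(n-\lambda'_m,\dots,n-\lambda'_1)$. Put $c(b)=D(b)$.

In case (O), let $\mathcal T(\lambda,\mu)$ be the set of $b\in B$ such that
$$\varepsilon_0(b)\le\ell,\qquad\varepsilon_1(b)=\dots=\varepsilon_{m-1}(b)=0\tag{4.1}$$
and $\operatorname{wt}b=(\lambda'_1-n,\dots,\lambda'_m-n)$. When $\theta=0$ we also allow the weight obtained by replacing $\lambda'_1$ with $M-\lambda'_1$. Put
$$c(b)=D(b)+\tfrac12\big(|\operatorname{wt}b|+|B|\big).$$

**Theorem 4.1.** *Assume (C) or (O), and let $\lambda-\mu$ lie in the root lattice.*

1. *Unless $\mathfrak g$ is orthogonal and $\ell=\theta=0$,*
$$K_{\lambda\mu}(q)=\sum_{b\in\mathcal T(\lambda,\mu)}q^{c(b)}.$$
2. *If $\mathfrak g$ is orthogonal and $\ell=\theta=0$, then $\sigma$ preserves $\mathcal T(\lambda,\mu)$ and $c$. The polynomial $K_{\lambda\mu}(q)$ is the sum of $q^{c}$ over all $\sigma$-orbits if $\lambda_n\ge0$, and over the orbits with two elements if $\lambda_n<0$.*

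**Theorem 4.2.** *For every type in §2.1, every $m\ge4$ and every tensor product $B$ of the crystals listed there,*
$$\operatorname{ch}B=\pi_mF_B .$$

Both theorems are proved in §5. Theorem 1.1 is the case $\ell=1$, $\theta=0$, $s_j=1$ of Theorem 4.1, since all weights of $B$ then satisfy $|\gamma|\equiv|B|\pmod2$.

**Example 4.3.** Take $so_3$, $\mu=0$ and $\lambda=k$, so that $B=B^{m,1}$. There is one path.

- For even $k$ it has weight $(0^k,(-1)^{m-k})$ and lies in $B(\omega_{m-k})$. So $c=\frac k2+\frac k2$.
- For odd $k$ it has weight $(1,0^{k-1},(-1)^{m-k})$ and lies in $B(\omega_{m-k+1})$. So $c=\frac{k-1}2+\frac{k+1}2$.

In both cases $K_{\lambda0}=q^k$.

The first application is an analogue of the limit formula of [NY].

**Corollary 4.4.** *In type $A^{(2)}_{2m-1}$ let $0\ge\gamma_1\ge\dots\ge\gamma_m$ with $|\gamma|$ even. Let $V(\Lambda_0:\gamma)\subset V(\Lambda_0)$ be the space of vectors of weight $\Lambda_0+\gamma$ modulo $\delta$ which are killed by $e_0,\dots,e_{m-1}$. Then*
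$$\operatorname{tr}_{V(\Lambda_0:\gamma)}(q^{-d})=\lim_{n\to\infty}q^{n^2+n+|\gamma|/2}\,K^{B_n}_{\lambda^{(n)}\mu^{(n)}}(q^{-1}),$$
*where $\lambda^{(n)}$ has columns of lengths $n+\gamma_a$ and $\mu^{(n)}=((m-2)^n)$.*

In [GILL] it is asked whether the sums of types $B^{(1)}_m$ and $D^{(1)}_m$ are generalized Kostka polynomials. The second application answers this for the non-spin nodes.

**Corollary 4.5.** *Let $B$ be of type $D^{(1)}_m$ ($\theta=0$) or $B^{(1)}_m$ ($\theta=1$), with $r_1\le r_2\le\cdots$. Let $\mu$ have the entry $m-r_j+\theta/2$ repeated $s_j$ times. Let $\lambda$ be a dominant weight of $D_n$ with coordinates in $\theta/2+\mathbf Z$ and $\lambda^+\subset(m^n)$. Form the sum (2.1) with $W$ and $\rho$ of type $D_n$, but with $\mathcal P_q$ of type $C_n$ for the Levi subalgebra $\bigoplus gl_{s_j}$. Its total over the set $\{\lambda,\bar\lambda\}$ is the coefficient of $\chi_{(n-\lambda'_m,\dots,n-\lambda'_1)}$ in $\operatorname{ch}B$.*

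### 4.6. Proof of the corollaries

By [KMN, N], the sets $u_{\Lambda_0}\otimes(B^{2,1})^{\otimes n}$ form an increasing sequence of Demazure crystals which exhausts $B(\Lambda_0)$. Summing the constants of Theorem 3.3 shows that $u_{\Lambda_0}\otimes b$ has weight $\Lambda_0+\operatorname{wt}b-(n^2-D(b))\delta$. This element is killed by $\tilde e_0,\dots,\tilde e_{m-1}$ exactly when (4.1) holds with $\ell=1$. So Corollary 4.4 follows from Theorem 4.1.

For Corollary 4.5, put $w_i=1/x_{n+1-i}$ in (3.1). The product $\pi_m\prod E(w_i)$ is a monomial times $S(x)^\theta\Pi(x,y)$, with $M=2n$ in the notation of the Appendix. The numerator of $\Omega\Phi_G\Phi$ is the Weyl denominator of $D_n$. Its denominator is the one in (2.2) for type $C_n$. Now apply Theorem 4.2 and (A.4) or (A.5). q.e.d.

## 5. Proof of Theorems 4.1 and 4.2

### 5.1. Reduction of the statement

Let $B$ be as in §4 and put $w_i=1/z_{n+1-i}$ in (3.1). Theorem 4.2 becomes
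$$\operatorname{ch}B=\Big\langle\prod_{i,a}(z_i+z_i^{-1}+y_a+y_a^{-1})\Big\rangle,\tag{5.1}$$
where
$$\langle g\rangle=[z^{\mu^+}]\ g(z)\,\frac{\prod_{i<j}(1-z_j/z_i)\prod_{i\le j}(1-1/z_iz_j)}{\prod_{i\prec j}(1-qz_j/z_i)\prod_{i<j}(1-q/z_iz_j)\prod_i p(1/z_i)} .$$
The blocks are now those of $\mu$. We have put $p(z)=1-qz^2$ for $\theta=0$, and $p(z)=1-tz$ for $\theta=1$.

In case (C), formula (2.2) says that $\langle\chi_\lambda\rangle=K_{\lambda\mu}$. So Theorem 4.1 follows from (5.1) and (A.3). In case (O) we shall prove two propositions.

**Proposition 5.2.** *The sum of $q^{c(b)}$ over $\mathcal T(\lambda,\mu)$ is $K_{\lambda\mu}$ if $\ell\ge1$, and $K_{\lambda\mu}+K_{\bar\lambda\mu}$ if $\ell=0$.*

**Proposition 5.3.** *Let $\ell=\theta=0$ and $\lambda_n\ge0$. Then $\sigma$ preserves $\mathcal T(\lambda,\mu)$ and $c$. The sum of $q^{c(b)}$ over the fixed points is $K_{\lambda\mu}-K_{\bar\lambda\mu}$.*

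The case $\ell=0$ of Proposition 5.2 overlaps with the type $D$ results of [GILL].

If $\ell=0$ and $\theta=1$, then $\lambda-\bar\lambda$ is not in the root lattice, so $K_{\bar\lambda\mu}=0$. Thus Proposition 5.2 gives part (1) of the theorem. Half the sum and half the difference of the two propositions give part (2).

### 5.4. Proof of Theorem 4.2

We show that the operator in Theorem 3.3, on the functions to which it is applied, does not depend on the rank. Related operators appear in [SZ, DK]. We use plethystic notation, so that $p_k[Y+(q-1)z]=p_k[Y]+(q^k-1)z^k$.

**Lemma 5.5.** *The degree of $F_B[Y+(q-1)z]$ in $z$ is at most $\max_j(r_j+s_j-1)$.*

Proof. The substitution multiplies the series in (3.1) by $\prod_i(1+qzw_i)/(1+zw_i)$. By [M, III.2], the coefficient of $z^k$ in this product, for $k\ge1$, is
$$(-1)^k(1-q)\sum_iw_i^k\prod_{j\ne i}\frac{w_i-qw_j}{w_i-w_j}.$$
Multiply the $i$-th term by $\Omega(w)$, and collect the factors containing both $w_i$ and $w_j$.

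- For $j<i$ they contain only nonnegative powers of $w_i$.
- For $i\prec j$ they cancel.
- For $j>i$ in the block of $i$ they leave $1-qw_j/w_i$.

The other factors of (3.1) are power series in $w_i$. So if the block of $i$ belongs to $B^{r,s}$, every exponent of $w_i$ is at least $k-s+1$. The coefficient of $w_i^r$ therefore vanishes for $k\ge r+s$. q.e.d.

We use induction on the number of factors, for all admissible $m$ at once. The empty product is trivial. Write $B=B^{r,s}\otimes B'$ as in Theorem 3.3, and put $F=F_{B'}$.

*Step 1.* Let $W_0$ be the classical Weyl group and $w_0$ its longest element. Let $w_r$ be the longest element of the group $D_r$ or $B_r$ of §2.1. For kind I, let $\tau$ be the element of length zero which exchanges the nodes $0$ and $1$. It inverts $v_1$, and in type $D^{(1)}_m$ it also inverts $y_m$. For kind II let $\tau=1$.

The element $w_r\tau^r$ inverts all of $v_1,\dots,v_r$, so it sends $\Lambda_0$ to $T_{\omega_r}\Lambda_0$. Hence it lies in $W_0T_{-\omega_r}W_0$. Both $\mathcal D_{T_{-\omega_r}}\mathcal D_{w_0}$ and $\mathcal D_{w_0}\mathcal D_{w_r}\tau^r\mathcal D_{w_0}$ are the Demazure operator of the longest element of this double coset. So on $W_0$-invariant functions
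$$\mathcal D_{T_{-\omega_r}}=\mathcal D_{w_0}\mathcal D_{w_r}\tau^r .$$

We evaluate $\mathcal D_{w_r}\tau^r$ on $e^{s\Lambda_0}\pi_mF$ by Weyl's formula. The function is symmetric in $v_1,\dots,v_r$, so only a sum over inversions of variables remains. Inverting $v_a$ adds $\xi_a=(q^{-1}-1)y_a+(q-1)y_a^{-1}$ to the alphabet. Theorem 3.3 and the induction hypothesis give
$$\operatorname{ch}B=q^C\,\mathcal D_{w_0}(\pi_m\Gamma),\qquad \Gamma=\sum_{I}\frac{\prod_{a\in I}v_a^{-s}}{\Delta_I}\,F\Big[Y+\sum_{a\in I}\xi_a\Big].\tag{5.2}$$
Here $I$ runs over the subsets of $\{1,\dots,r\}$, with $|I|\equiv r\pmod 2$ for kind I. The denominator $\Delta_\emptyset$ is $\prod_{a<b\le r}(1-1/v_av_b)$, multiplied by $\prod_{a\le r}(1-1/v_a)$ for kind II. The denominator $\Delta_I$ is obtained from it by inverting the $v_a$ with $a\in I$.

*Step 2.* The expression $\Gamma$ does not depend on $m$. Write $Y=Y'+\sum_{a\le r}(y_a+y_a^{-1})$. Then $\Gamma$ is the image of a Laurent polynomial in $y_1,\dots,y_r$ under Demazure operators, with $Y'$ held fixed. So it is a Laurent polynomial. Returning to $Y$, we may write
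$$\Gamma=\sum_{\gamma\in\mathbf Z^r}\Gamma_\gamma[Y]\,y^\gamma .$$

Let $y_a\to0$ with $Y$ fixed. The terms of (5.2) with $a\notin I$ are regular. In a term with $a\in I$, the factor $v_a^{-s}/\Delta_I$ vanishes to order at least $s+r-1$. By Lemma 5.5, the other factor has a pole of order at most $m+s-1$. Therefore
$$\Gamma_\gamma\ne0\ \Longrightarrow\ \gamma_a\ge r-m\ \text{ for all }a.\tag{5.3}$$

*Step 3.* For a partition $\nu$ let $[\nu]$ be the universal character of the Appendix. Let $\gamma\in\mathbf Z^r$. If $(\gamma_a+r-a)_a$ is a permutation of $(\nu_a+r-a)_a$ for a partition $\nu$, put $[\gamma]=\pm[\nu]$ with the sign of the permutation. Otherwise put $[\gamma]=0$.

We claim that $\mathcal D_{w_0}y^\gamma=\pi_m[\gamma]$ when (5.3) holds. Indeed, every coordinate of $\gamma+\rho$ then lies in $\rho_m+\mathbf Z_{\ge0}$. If $\gamma_a+r-a<0$ for some $a$, then $\gamma_a+\rho_a=\rho_b$ for some $b>r$, and both sides vanish. Otherwise the claim follows by permuting the first $r$ coordinates.

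Thus $\operatorname{ch}B=\pi_m\widetilde F$ for every admissible $m$, where $\widetilde F=q^C\sum_\gamma\Gamma_\gamma[Y]\,[\gamma]$ does not depend on $m$. For large $m$ Theorem 3.4 gives $\pi_m\widetilde F=\pi_mF_B$, and $\pi_m$ is injective in the degrees which occur. Hence $\widetilde F=F_B$. q.e.d.

### 5.6. Proof of Proposition 5.2

Let $J=\{0,\dots,m-1\}$, and let $\mathcal D_J$ be the Weyl symmetrizer of its root system. This is $D_m$ for $\theta=0$ and $B_m$ for $\theta=1$. Its weights are written in the order $v_m,\dots,v_1$. For $b$ of weight $\gamma$ put
$$\zeta(b)=(\ell/2-\gamma_m,\dots,\ell/2-\gamma_1).$$
Let $X(\zeta)$ be the sum of $q^{c(b)}$ over the $b$ which satisfy (4.1) and $\zeta(b)=\zeta$. The set $\mathcal T(\lambda,\mu)$ corresponds to
$$\zeta(\lambda)=(M/2-\lambda'_m,\dots,M/2-\lambda'_1),$$
together with $\overline{\zeta(\lambda)}$ when $\theta=0$.

*Step 1.* We use the cancellation argument of [Li, SS]. Put $x(b)=e^{\ell\Lambda_0}q^{D(b)}y^{\operatorname{wt}b}$.

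**Lemma 5.7.** *$\mathcal D_J(e^{\ell\Lambda_0}\operatorname{ch}B)$ is the sum of $\mathcal D_Jx(b)$ over the $b$ satisfying (4.1).*

Proof. Realize the $J$-crystal $B$ by Littelmann paths, translated by $\ell\Lambda_0+\rho_J$. Condition (4.1) says that the path of $b$ meets no wall. If it does meet one, let $i$ be the least index of a wall met at the first such moment.

The elements of the $i$-string of $b$ with $\varepsilon_i>\ell\delta_{i0}$ form a substring containing $b$. Their paths agree up to that moment. So reversing the substring defines an involution $b\mapsto b^*$.

A $0$-arrow $\tilde e_0$ inside the substring starts at an element with $\varepsilon_0\ge\ell+2>\max s_j$. By Theorem 3.3 (1), $x(b)$ is therefore multiplied by $e^{\alpha_i}$ at each step up the substring. Hence $e^{\rho_J}x(b^*)=s_i(e^{\rho_J}x(b))$, and the contributions cancel. q.e.d.

Let $U$ be the list of the $2n$ quantities $tz_i^{\pm1}$. We have
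$$\prod_i(z_i+z_i^{-1}+y_a+y_a^{-1})=(v_a/t)^n\prod_{u\in U}(1+u/v_a).$$
Also $|B|=mn-|\mu^+|$. So (5.1) and Lemma 5.7 give
$$\sum_\zeta X(\zeta)\chi_\zeta(v)=t^{-|\mu^+|}\langle\Theta\rangle,\qquad\Theta=\mathcal D_J\prod_a\Big(v_a^{M/2}\prod_{u\in U}(1+u/v_a)\Big).\tag{5.4}$$

*Step 2.* For $x\in SO_M$ put $\Pi(x,v)=\prod_{a=1}^mv_a^{-M/2}\det(v_a+x)$. Integrals are taken over the compact group, with total mass one. The next formula is of a known type [BG, HPZ]. We prove it in the range we need.

**Lemma 5.8.** *For $k\le M$ and $m\ge1$, as power series in $u_1,\dots,u_k$,*
$$\int\Pi(x,v)\frac{\prod_{i\le j}(1-u_iu_j)}{\prod_i\det(1-u_ix)}\,dx=\sum\frac{\prod_av_a^{M/2}\prod_{i,a}(1+u_i/v_a)}{\prod_{a<b}(1-1/v_av_b)},$$
*where the sum is over the $2^m$ substitutions $v_a\mapsto v_a^{\pm1}$.*

Proof. Fix a degree $d$ in the $u_i$. For $m\ge2$, multiply by $v_m^{-M/2}$ and let $v_m\to\infty$. The terms in which $v_m$ is inverted are $O(v_m^{k-M-m+1})$ and disappear. So the identity for $m$ implies the one for $m-1$, and we may assume $m\ge d$.

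Expand both sides in the $s_\nu(u)$, using (A.2) and the dual Cauchy identity. The partitions which occur have $\nu_1\le m$ and $\nu'_1\le M$. With $l_a=M/2-\nu'_a+a-1$, we must show
$$\int\Pi(x,v)\,o_\nu(x)\,dx=\frac{2\det(v_a^{l_b}+v_a^{-l_b})}{\det(v_a^{b-1}+v_a^{1-b})}.$$
Both sides are alternating in the $l_a$ and even in each $l_a$. On the left this follows from the determinant in (A.2) and $E_j(x)=E_{M-j}(x)$.

Since $|l_a|\le M/2+m-1$, we may assume that $\nu$ is a partition with at most $M/2$ parts. Then $o_\nu=\hat\chi_\nu$. By (A.4) both sides equal $\chi_{\zeta(\nu)}+\chi_{\overline{\zeta(\nu)}}$. q.e.d.

We apply the lemma to the list $U$, which is allowed because $2n\le M$. Put
$$\Psi(x)=\frac{\prod_{i\le j}(1-u_iu_j)}{\prod_i(1+u_i)^\theta\det(1-u_ix)} .$$
For $\theta=1$ we use $m+1$ variables and set $v_{m+1}=1$. This multiplies $\Pi$ by $\det(1+x)$, which is $S(x)^2$ for even $M$ and $2S(x)^2$ for odd $M$. Let $\bar\Theta$ be $\Theta$ with $v_1$ inverted. We obtain
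$$\int\Pi\,S^{2\theta}\,\Psi\,dx=\begin{cases}\Theta+\bar\Theta&\theta=0,\\ \Theta&\theta=1,\ \ell=1,\\ 2\Theta&\theta=1,\ \ell=0.\end{cases}\tag{5.5}$$

*Step 3.* The following computation is modelled on the removal of the first column of a nilpotent orbit in [KP].

**Lemma 5.9.** *We have $S^\theta\langle\Psi\rangle=t^{|\mu^+|}\mathcal O$, where $\mathcal O=\mathcal O_\mu$ for $\ell\ge1$ and $\mathcal O=\mathcal O_\mu+\mathcal O_{\bar\mu}$ for $\ell=0$.*

Proof. The denominator in the definition of $\langle\ \rangle$ cancels against factors of $\Psi$. Hence $\langle\Psi\rangle$ is the constant term of $N(z)/\prod_i\det(1-tz_ix)\det(1-tx/z_i)$, where
$$N(z)=(1-q)^nz^{-\mu^+}\prod_{i<j}(1-z_j/z_i)(1-qz_iz_j)\prod_{i\le j}(1-1/z_iz_j)\ {\prod}'(1-qz_i/z_j)\prod_ip(z_i).$$
The product $\prod'$ is over the pairs $i\ne j$ such that $i<j$ or $i,j$ lie in the same block.

If $i$ lies in the $h$-th block, the degree of $N$ in $z_i$ is at most $2n+s_h-1-\theta-\lfloor a_h\rfloor$. By (O) this is less than $M$.

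Take $|t|<1$ and $x$ generic in the compact torus. We move each contour $|z_i|=1$ outwards. By the degree bound there is no residue at infinity. The poles are at $z_i=\xi_i/t$, where $\xi_i$ is an eigenvalue of $x$.

The numerator vanishes if $\xi_i=1$, or if $\xi_i=\xi_j^{\pm1}$ with $i\neq j$. So only those sequences contribute for which the eigenvalues of $x$ are $\xi_1^{\pm1},\dots,\xi_n^{\pm1}$ together with those of some $x_0\in SO_\ell$. The contribution of such a sequence is
$$N(\xi/t)\Big/\prod_i\Big(\prod_{\eta\ne\xi_i}(1-\xi_i/\eta)\prod_\eta(1-q\eta/\xi_i)\Big),$$
where $\eta$ runs over the eigenvalues of $x$. After cancellation this is
$$\frac{t^{|\mu^+|}\xi^{-\mu^+}\prod_i(1+\xi_i)^{-\theta}}{\prod_{i<j}(1-\xi_i/\xi_j)(1-\xi_i\xi_j)(1-q/\xi_i\xi_j)\prod_{i\prec j}(1-q\xi_j/\xi_i)\prod_i\det(1-\xi_ix_0)\det(1-qx_0/\xi_i)} .$$

Multiplying by $S^\theta$ turns the numerator into $t^{|\mu^+|}\xi^{-\mu}$. With $x_i=1/\xi_i$, the result is $t^{|\mu^+|}$ times the summand of (2.3), summed over the Weyl group of $so_\ell$.

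For $\ell\ge1$ the sequences $\xi$ correspond to the cosets of that group in $W$, and we get $\mathcal O_\mu$. For $\ell=0$ they correspond to all signed permutations, and we get $\mathcal O_\mu+\mathcal O_{\bar\mu}$. q.e.d.

*Step 4.* Apply $\langle\ \rangle$ to (5.5), and use (5.4) and Lemma 5.9. Expand $S^\theta\Pi$ by (A.4) or (A.5), and take the coefficient of $\chi_\zeta(v)$ with $\zeta=\zeta(\lambda)$. Let $g$ be the size of the set $\{\lambda,\bar\lambda\}$.

The left side is $\int\hat\chi_\lambda\mathcal O$. It equals $gK_{\lambda\mu}$ for $\ell\ge1$, because then $\mu=\bar\mu$. It equals $g(K_{\lambda\mu}+K_{\bar\lambda\mu})$ for $\ell=0$.

For $\theta=0$ the right side is $X(\zeta)+X(\bar\zeta)$, and $\zeta=\bar\zeta$ exactly when $g=2$. For $\theta=1$ the right side is $gX(\zeta)$. In both cases it is $g\sum_{b\in\mathcal T(\lambda,\mu)}q^{c(b)}$. q.e.d.

### 5.10. Proof of Proposition 5.3

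Now $B$ is a product of columns $B^{r,1}$ of type $A^{(2)}_{2m-1}$ with $r\le m-1$. Condition (4.1) says that $b$ is $J$-highest, so $\sigma$ preserves $\mathcal T(\lambda,\mu)$.

The character of $B^{r,1}$ at $q=1$ is $E_r(y_1^{\pm1},\dots,y_m^{\pm1})$, which is irreducible for $D_m$. So $B^{r,1}$ has a unique $J$-highest element $u_r$. It has weight $(0^{m-r},(-1)^r)$, and $D(u_r)=0$.

*Step 1.* Put
$$H^\dagger(b_1,b_2)=H(b_1,b_2)+\tfrac12\big(|\operatorname{wt}b_2|-|\operatorname{wt}b_2'|\big).$$
The operator $\tilde e_0$ lowers $|\operatorname{wt}|$ by $2$, the operator $\tilde e_m$ raises it by $2$, and the others preserve it. It follows that $H^\dagger$ obeys the rule of §3.1 with the node $m$ in place of $0$. It vanishes on $u_r\otimes u_{r'}$. These properties determine $H^\dagger$. Since $\sigma$ commutes with $\iota$, the function $H^\dagger$ is $\sigma$-invariant.

If $b$ is $J$-highest, then each $b_j^{(1)}$ is $J$-highest and so equals $u_{r_j}$. Hence
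$$c(b)=\sum_{i<j}H^\dagger(b_i,b_j^{(i+1)}).\tag{5.6}$$
Thus $c$ is $\sigma$-invariant. If $\lambda_n=0$, the weights of $\mathcal T(\lambda,\mu)$ have $\gamma_1\ne0$, so there are no fixed points. From now on let $\lambda_n>0$.

*Step 2.* Give the fixed points the operators $\tilde e_m,\dots,\tilde e_2,\tilde e_0\tilde e_1$, labelled $0,\dots,m-1$. We claim that $(B^{r,1})^\sigma$ is the column crystal of height $r$ and type $C^{(1)}_{m-1}$. This is the construction of [FOS], and the following argument includes the case $r=m-1$.

By [NS], the fixed points of a diagram automorphism on a highest weight crystal form the corresponding crystal of the orbit Lie algebra. For $D_m$ that algebra is $C_{m-1}$. So without the label $0$, the set $(B^{r,1})^\sigma$ is the crystal $B(\omega_r)$ of type $C_{m-1}$. Without the label $m-1$ it is a union of $\{2,\dots,m\}$-components of $B^{r,1}$ with the same character. Hence it is again $B(\omega_r)$.

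The column crystal of type $C^{(1)}_{m-1}$ has the same two restrictions. The two resulting isomorphisms agree, because $B(\omega_r)$ is multiplicity free for $gl_{m-1}$. This proves the claim.

Fixed points satisfy $\varepsilon_0=\varepsilon_1$ and $\varphi_0=\varphi_1$. So $B^\sigma$ is the tensor product of these column crystals. By uniqueness, $\iota$ and $H^\dagger$ restrict to its isomorphism and energy function. By (5.6), $c$ is its energy on highest weight elements.

*Step 3.* The fixed points of $\mathcal T(\lambda,\mu)$ are the highest weight elements of $B^\sigma$ of weight $(n-\lambda'_m,\dots,n-\lambda'_2)$. Apply Theorem 3.5 with $k=m-1$ to the partitions $\lambda-(1^n)$ and $\mu-(1^n)$. Since $\rho_C=\rho_D+(1^n)$, the sum over the fixed points is
$$\sum_{w\in W(C_n)}\operatorname{sgn}(w)\,\mathcal P_q\big(w(\lambda+\rho_D)-\mu-\rho_D\big),$$
with $\mathcal P_q$ of type $D_n$. Splitting $W(C_n)$ into the two cosets of $W(D_n)$ gives $K_{\lambda\mu}-K_{\bar\lambda\mu}$. q.e.d.

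## 6. Summary and Discussion

Together with [NY], Theorem 4.1 gives a positive energy formula for the Kostka polynomial of every classical root system and every pair of dominant weights. Types $B$, $C$ and $D$ are all carried by crystals of twisted type $A$. The orthogonal and symplectic cases differ in the node which is left out of the highest weight condition.

For parabolic polynomials the result is incomplete. We do not treat $sp_M$ with $\ell>0$, or $so_M$ outside (O). Condition (O) enters twice: in the cancellation of Lemma 5.7, and in the vanishing of the residue at infinity in Lemma 5.9. Beyond it we expect that the boundary term $D(b_j^{(1)})$ has to be modified. Theorem 4.2 omits type $C^{(1)}_m$ and the spin nodes. The method depends on Howe duality and says nothing about exceptional root systems.

## Appendix – Character Identities

Let $sp_\nu$ and $o_\nu$ be the universal characters [KT]. Write $[\nu]=sp_\nu$ for symplectic $G$ and $[\nu]=o_\nu$ for orthogonal $G$. Then $\pi_m[\nu]=\chi_\nu$ if $\nu$ has at most $m$ parts (fewer than $m$ for $SO_{2m}$). Littlewood's identities and the dual Jacobi–Trudi formula are
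$$\sum_\nu[\nu]\,s_{\nu'}(w)=\Phi_G(w)\prod_iE(w_i),\tag{A.1}$$
$$\sum_\nu o_\nu(x)s_\nu(u)=\frac{\prod_{i\le j}(1-u_iu_j)}{\prod_i\det(1-u_ix)},\qquad o_\nu=\tfrac12\det\big(E_{\nu'_a-a+b}+E_{\nu'_a-a-b+2}\big)_{a,b\le m}\quad(\nu_1\le m).\tag{A.2}$$
Let $\hat\chi_\lambda$ be the sum of the distinct characters among $\chi_\lambda,\chi_{\bar\lambda}$. On $SO_M$ we have $o_\nu=\hat\chi_\nu$ if $\nu$ has at most $M/2$ parts.

Put
$$\Pi(x,v)=\prod_{a\le m}v_a^{-M/2}\det(v_a+x),\qquad S(x)=\prod_{i\le M/2}(x_i^{1/2}+x_i^{-1/2}),$$
and $\zeta(\lambda)=(M/2-\lambda'_m,\dots,M/2-\lambda'_1)$. The skew Howe dualities [Ha, Ho] give
$$\prod_{i\le n,\,a\le m}(x_i+x_i^{-1}+y_a+y_a^{-1})=\sum_{\lambda\subset(m^n)}\chi^{C_n}_\lambda(x)\,\chi^{C_m}_{(n-\lambda'_m,\dots,n-\lambda'_1)}(y),\tag{A.3}$$
$$\Pi(x,v)=\sum_\lambda\hat\chi_\lambda(x)\,\hat\chi^{D_m}_{\zeta(\lambda)}(v),\tag{A.4}$$
$$S(x)\Pi(x,v)=\sum_\lambda\hat\chi_{\lambda+(\frac12,\dots,\frac12)}(x)\,\chi^{B_m}_{\zeta(\lambda)}(v).\tag{A.5}$$
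In the last two sums $\lambda$ runs over the partitions with at most $M/2$ parts and $\lambda_1\le m$.
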